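\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\Fbar}{\overline{\mathbf{F}}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\BB}{\mathbf{B}_{+}}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Div}{div}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\begin{document}

\title{The Nakai--Moishezon criterion over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{2020\,\emph{Mathematics Subject Classification}. Primary 14C20; Secondary 14G15, 14G17.}

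\begin{abstract}
Let $k$ be the algebraic closure of a finite field of characteristic $p\geq 5$. For every
$n\geq 2$ we construct a line bundle on a normal projective $n$-fold over $k$ which is ample
on every proper subvariety, but is not ample. It follows that ampleness on smooth projective
varieties over $k$ cannot be tested on subvarieties of bounded dimension. Over uncountable
fields, such examples were obtained by Mumford, Subramanian and Mehta from very general
vector bundles on curves.
\end{abstract}

\maketitle

\section{Introduction}

Let $L$ be a nef line bundle on a projective variety $X$ over an algebraically closed field
$k$. Call a subvariety $V\subseteq X$ \emph{null} if $\dim(V)>0$ and $(L^{\dim(V)}\cdot V)=0$.
By the Nakai--Moishezon criterion, $L$ is ample exactly when there are no null subvarieties.
More precisely, their union is the augmented base locus $\BB(L)$. This is due to Nakamaye
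\cite{Nakamaye} for smooth varieties in characteristic zero, to Cascini,
M\textsuperscript{c}Kernan and Musta\c{t}\u{a} \cite{CMM} in positive characteristic, and to
Birkar \cite{Birkar} in general.

Over an uncountable field, these statements need subvarieties of all dimensions. Mumford
found a line bundle on a complex surface which has positive degree on all curves and is not
ample \cite[Example I.10.6]{Hartshorne}. His construction was extended to higher dimensions in
\cite{Subramanian}, and to uncountable fields of positive characteristic in \cite{MS}. It
relies on a very general vector bundle on a curve, and it breaks down over $\Fbar$ (see
\cite{BS}). Nef line bundles are better behaved over $\Fbar$ in other ways as well
\cite{Artin,Keel}, and Keel asked whether on a smooth surface over this field ampleness can
be tested on curves \cite[Question 0.9]{Keel2}. One could hope, much more modestly, that over
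$\Fbar$ it can be tested on subvarieties of some bounded dimension. Our main result says that
this is not so: there is no dimension that can be left out.

\begin{theorem}\label{thm_main}
Let $k=\Fbar$ with $p\geq 5$, and let $n\geq 2$.
\begin{enumerate}
\item[i)] There are a normal projective variety $Y$ of dimension $n$ over $k$ and a line
bundle $L$ on $Y$ which is ample on every proper subvariety of $Y$, such that $(L^n)=0$ and
$H^0(Y,L^m)=0$ for all $m\geq 1$.
\item[ii)] There is a nef and big line bundle $M$ on a smooth projective rational variety over
$k$ which has exactly one null subvariety. This subvariety is isomorphic to $Y$, and it is
equal to $\BB(M)$.
\end{enumerate}
\end{theorem}

For vector bundles the same phenomenon occurs on every variety, and one can prescribe where
ampleness fails.

\begin{theorem}\label{thm_bundles}
Let $V$ be a projective variety over $\Fbar$, with $p\geq 5$, and let $V_1,\ldots,V_r$ be
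subvarieties of $V$ of positive dimension. There is a nef vector bundle $E$ on $V$ whose
restriction to a subvariety $W\subseteq V$ is ample if and only if $W$ contains none of the
$V_i$.
\end{theorem}

In particular, $\PP^n$ carries a vector bundle which is ample on every hypersurface without
being ample.

The closest published results over $\Fbar$ that we know of are those of Totaro \cite{Totaro}
and Langer \cite{Langer}. They construct nef line bundles that are not semiample, on smooth
surfaces and threefolds; all of these have null curves. We point out two limitations of
Theorem~\ref{thm_main}. The variety $Y$ is singular, so that Keel's question, as posed for
smooth surfaces, is not settled here. Also, our argument does not cover $p=2$ and $p=3$.

The proof has two parts. The following statement, valid over every algebraically closed
field, produces examples of arbitrary dimension with no very general choices.

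\begin{theorem}\label{thm_product}
Suppose that some normal projective rational surface over $k$ carries a line bundle which has
positive degree on every curve and is not ample. Then for every $n\geq 2$ there is a normal,
Cohen--Macaulay, projective $n$-fold over $k$ carrying a line bundle which is ample on every
proper subvariety and is not ample.
\end{theorem}

The $n$-fold is a fibre product of $n-1$ surfaces over $\PP^1$, arranged so that all its
effective divisor classes come from the factors. The other part is the construction of a
surface to start from. Its line bundle is invariant under a purely inseparable endomorphism,
which makes it nef. A section would give an invariant pluricanonical form on a formal curve,
and we exclude this with the Cartier operator. The endomorphism is modelled on Drinfeld's
partial Frobenius maps \cite{Drinfeld}. Its formula is a variant of Hirota's discrete
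sine-Gordon equation \cite{Hirota}, and it is made regular by the mechanism known as
singularity confinement \cite{GRP}. The local invariant that we use is the iterative residue,
whose role in positive characteristic is studied in \cite{LRL}.

The results that hold over any field, including Theorem~\ref{thm_product}, are collected in
\S 2. In \S 3 we construct the surface and prove Theorems~\ref{thm_main} and
\ref{thm_bundles}.

\section{Critical line bundles and fibre products}

Throughout this section $k$ is an arbitrary algebraically closed field. Varieties are integral,
subvarieties are closed, and $\PP(E)$ parametrizes rank one quotients of $E$. We often write
line bundles additively.

A line bundle $L$ on a projective variety $Y$ of dimension $n\geq 2$ will be called
\emph{critical} if it is ample on every proper subvariety of $Y$, but not on $Y$. Such an $L$
is nef, and $(L^n)=0$ by the Nakai--Moishezon criterion. No positive power of $L$ has a nonzero
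section, since $(L^{n-1}\cdot D)>0$ for every effective divisor $D\neq 0$. The pull-back of $L$
by a finite surjective morphism of varieties is again critical.

We first arrange for a surface to be fibred over $\PP^1$. Resolutions are always taken to be
isomorphisms over the smooth locus.

\begin{lemma}\label{lem_fibration}
Let $X$ be a normal projective rational surface. There is a finite surjective morphism
$X'\to X$ from a normal surface $X'$ such that
\begin{enumerate}
\item[i)] $X'$ has a morphism onto $\PP^1$ with smooth connected general fibre;
\item[ii)] $X'$ has a resolution $\wt{X}'$ with $H^1(\wt{X}',\cO_{\wt{X}'})=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $H$ be very ample on $X$, let $s_0,s_1,s_2\in H^0(X,H)$ be general, and let
$X'\subset X\times\PP^1$ be defined by $s_0t_0^2+s_1t_0t_1+s_2t_1^2=0$. The $s_i$ have no common
zero, so $X'\to X$ is finite and flat of degree two. It is \'etale over the finitely many singular
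points of $X$, and $X'$ is smooth over the smooth locus of $X$ by Bertini's theorem. Hence $X'$
is normal, and if $\wt{X}\to X$ is a resolution, then $\wt{X}'=X'\times_X\wt{X}$ is smooth.

The direct image of $\cO_{\wt{X}'}$ on $\wt{X}$ is an extension of $H^{-1}$ by $\cO_{\wt{X}}$. We
have $H^1(\wt{X},\cO_{\wt{X}})=0$, and $|H|$ contains a smooth connected curve that avoids the
singular points. Therefore $H^i(\wt{X},H^{-1})=0$ for $i=0,1$. This shows that $\wt{X}'$ is
connected and proves ii). The fibre of $X'\to\PP^1$ over $(1:0)$ is the smooth connected curve
$s_0=0$, which proves i).
\end{proof}

Keep this notation. Let $\Sigma\subset\PP^1$ be a finite set outside of which the fibres of
$X'\to\PP^1$ are smooth and connected. Given $r\geq 1$, choose automorphisms $g_1,\ldots,g_r$ of
$\PP^1$ such that the sets $\Sigma_i=g_i(\Sigma)$ are pairwise disjoint. Let $X_i$ and $\wt{X}_i$
be copies of $X'$ and $\wt{X}'$, mapping to $\PP^1$ by the given fibration followed by $g_i$, and put
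$$Y_r=X_1\times_{\PP^1}\cdots\times_{\PP^1}X_r,\qquad
\wt{Y}_r=\wt{X}_1\times_{\PP^1}\cdots\times_{\PP^1}\wt{X}_r.$$
Both are flat over $\PP^1$ with geometrically integral generic fibre, so they are varieties of
dimension $r+1$. Near any point of $\PP^1$, at most one factor fails to be smooth over $\PP^1$.
It follows that $Y_r$ is normal and Cohen--Macaulay, and that $\wt{Y}_r$ is a resolution of it.
We denote by $p_i\colon\wt{Y}_r\to\wt{X}_i$, $\pi_i\colon\wt{X}_i\to\PP^1$ and
$\pi\colon\wt{Y}_r\to\PP^1$ the projections.

\begin{lemma}\label{lem_effective}
Every effective divisor $D$ on $\wt{Y}_r$ is linearly equivalent to $\sum_ip_i^*D_i$, for some
effective divisors $D_i$ on $\wt{X}_i$.
\end{lemma}

\begin{proof}
Let $K=k(\PP^1)$, let $C_i$ be the generic fibre of $\pi_i$, and let $J_i$ be its Jacobian. The
Brauer group of $K$ vanishes, so every Galois invariant class in the Picard group of $C_i$ over
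a separable closure $K^s$ comes from $\Pic(C_i)$. In particular $J_i(K)$ is a subquotient of
$\Pic(\wt{X}_i)$. By Lemma~\ref{lem_fibration} ii) it is finitely generated.

We claim that $\Hom_K(J_i,J_j)=0$ for $i\neq j$. Let $A\subseteq J_j$ be the image of a
homomorphism, and let $\ell$ be a prime invertible in $k$. The rational Tate module $V_\ell A$ is
a quotient of $V_\ell J_i$, so it is unramified outside $\Sigma_i$. It is a submodule of
$V_\ell J_j$, so it is unramified outside $\Sigma_j$. Since $\Sigma_i\cap\Sigma_j=\emptyset$ and
$\PP^1$ is simply connected, the Galois action on $V_\ell A$ is trivial. Thus $J_j(K)$ contains
all points of $A$ of $\ell$-power order, and finite generation forces $A=0$.

By the theorem of the cube, over $K^s$ there is a Galois equivariant exact sequence
$$0\to\bigoplus_i\Pic(C_i)\to\Pic(C_1\times\cdots\times C_r)\to\bigoplus_{i<j}\Hom(J_i,J_j)\to 0.$$
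Taking invariants, we see that every line bundle on the generic fibre of $\pi$ is a product of
pull-backs from the $C_i$. Because the $\Sigma_i$ are disjoint, every component of a closed fibre
of $\pi$ is the pull-back of a curve on some $\wt{X}_i$. We conclude that
$\cO(D)\simeq\bigotimes_ip_i^*N_i$ for some line bundles $N_i$ on $\wt{X}_i$.

The sheaves $\pi_{i*}N_i$ are locally free. By flat base change and the projection formula,
$$\pi_*\cO(D)\simeq\pi_{1*}N_1\otimes\cdots\otimes\pi_{r*}N_r.$$
Write each $\pi_{i*}N_i$ as a direct sum of line bundles, and let $a_i$ be the largest degree of a
summand. As the tensor product has a nonzero section, $a=\sum a_i\geq 0$. Each
$N_i\otimes\pi_i^*\cO(-a_i)$ has a nonzero section. We take the $D_i$ to be the divisors of these
sections, adding $a$ fibres of $\pi_1$ to the first one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_product}]
Let $L$ be a critical line bundle on the normal rational surface $X$. With the above notation,
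let $L_i$ be the pull-back of $L$ to $X_i$, as well as to any variety mapping to $X_i$. We show by
induction on $r$ that $\cL_r=L_1+\cdots+L_r$ is critical on $Y_r$. The case $r=1$ is clear, so
suppose that $r\geq 2$.

Let $\delta>0$ be the degree of $L_i$ on the fibres of $\pi_i$. The morphism $p_i$ is flat, and its
general fibre is a product of $r-1$ curves, on which $\prod_{j\neq i}L_j$ has degree
$\delta^{r-1}$. Since $(L^2)=0$, each class $L_i^2$ is numerically trivial on $\wt{Y}_r$. Hence
$\cL_r^r\equiv r!\,L_1\cdots L_r$, and
\begin{equation}\label{eq_degree}
(\cL_r^r\cdot p_i^*D_i)=r!\,\delta^{r-1}(L_i\cdot D_i)
\end{equation}
for every divisor $D_i$ on $\wt{X}_i$. In particular $(\cL_r^{r+1})=0$, and $\cL_r$ is not ample.

Let $W\subset Y_r$ be a subvariety of dimension less than $r$. Its image in $Y_{r-1}$ is a proper
subvariety, on which $\cL_{r-1}$ is ample by induction. Since $L_r$ is relatively ample over
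$Y_{r-1}$, the line bundle $c\cL_{r-1}+L_r$ is ample on $W$ for $c\gg 0$. Adding the nef line bundle
$(c-1)L_r$, we find that $\cL_r$ is ample on $W$.

By the Nakai--Moishezon criterion, it remains to show that $(\cL_r^r\cdot W)>0$ for every prime
divisor $W$ on $Y_r$. By Lemma~\ref{lem_effective}, the strict transform of $W$ is linearly
equivalent to $\sum p_i^*D_i$, with all $D_i$ effective. If $(\cL_r^r\cdot W)=0$, then
(\ref{eq_degree}) gives $(L_i\cdot D_i)=0$ for every $i$. As $L_i$ has positive degree on all
curves in $X_i$, the divisor $D_i$ is exceptional over $X_i$. Then $p_i^*D_i$ is exceptional over
$Y_r$. Pushing forward, we find that $W$ is linearly equivalent to zero, which is absurd.
\end{proof}

The next lemma will let us move from singular varieties to smooth ones.

\begin{lemma}\label{lem_extension}
Let $V_0$ be a subvariety of a projective variety $V$, and let $G$ be a nef vector bundle on
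$V_0$. There are a nef vector bundle $E$ on $V$ and a surjection $E\to G$ such that every null
subvariety of $\cO_{\PP(E)}(1)$ is contained in $\PP(G)$.
\end{lemma}

\begin{proof}
Choose a presentation $E_1\to E_0\to G\to 0$ by vector bundles on $V$. If $A$ is sufficiently ample,
we can embed $E_1$ as a subbundle of some $A^{\oplus s}$. The cokernel $E$ of
$E_1\to E_0\oplus A^{\oplus s}$ is locally free, and we have an exact sequence
$$A^{\oplus s}\to E\to G\to 0.$$
Put $\xi=\cO_{\PP(E)}(1)$. The sequence shows that $\xi-A$ is globally generated outside $\PP(G)$.
For $c\gg 0$ the line bundle $\xi+cA$ is ample, and
$$(c+1)\xi=(\xi+cA)+c(\xi-A).$$
Hence $\xi$ is big on every subvariety that is not contained in $\PP(G)$. Applying this to curves,
and using that $G$ is nef, we see that $\xi$ is nef.
\end{proof}

Finally, we push a critical line bundle down to projective space.

\begin{lemma}\label{lem_pushforward}
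If some Cohen--Macaulay projective $n$-fold $Y$ carries a critical line bundle $L$, then there is
a nef vector bundle on $\PP^n$ which is ample on every proper subvariety and is not ample.
\end{lemma}

\begin{proof}
Embed $Y$ in $\PP^N$ so that its secant variety has dimension $2n+1$. Projection from a general
linear subspace $\Lambda$ of codimension $n+1$ gives a finite, flat, generically \'etale morphism
$\rho\colon Y\to\PP^n$. Consider the irreducible variety of triples $(y,y',z)$, where $y\neq y'$ lie
in $Y$ and $z$ lies on the line joining them. By Bertini's irreducibility theorem
\cite[Th\'eor\`eme 6.3]{Jouanolou}, the triples with $z\in\Lambda$ form an irreducible set. Hence
so do the pairs $y\neq y'$ with $\rho(y)=\rho(y')$, and the Galois group of $\rho$ is doubly
transitive. We will show that $G=\rho_*L^m$ has the required properties for $m\gg 0$. It is not
ample, since $L^m$ is a quotient of $\rho^*G$.

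Let $\wh{\rho}\colon\wh{Y}\to\PP^n$ be the normalization of $\PP^n$ in the Galois closure of $\rho$,
and let $\sigma_1,\ldots,\sigma_d\colon\wh{Y}\to Y$ be the distinct morphisms over $\PP^n$. Put
$A=\wh{\rho}^{\,*}\cO(1)$ and $L_i=\sigma_i^*L$. The $L_i$ are critical. Their sum is the pull-back of
the norm of $L$, so it is a positive multiple of $A$. As $(L_1^{n-1}\cdot A)>0$ and $(L_1^n)=0$, we have
$(L_1^{n-1}\cdot L_j)>0$ for some $j\neq 1$. Then $L_1+L_j$ is ample by the Nakai--Moishezon criterion.
By double transitivity, $L_i+L_j$ is ample whenever $i\neq j$. Fix $\varepsilon>0$ such that all
$L_i+L_j-2\varepsilon A$ with $i\neq j$ are nef.

The scheme $\wh{Y}\times_{\PP^n}Y$ is flat and generically \'etale over $\wh{Y}$, so it is the reduced
union of the graphs of the $\sigma_j$. Given $i$, order these graphs starting with the $i$th, and
filter the structure sheaf by the ideals of the partial unions. This gives a filtration of
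$\wh{\rho}^{\,*}G$ with quotients
$$L_i^m\quad\text{and}\quad\cJ_{ij}\otimes L_j^m\ \ (j\neq i),$$
where the $\cJ_{ij}$ are coherent sheaves on $\wh{Y}$ that do not depend on $m$. Choose $c\geq 0$ such
that all $\cJ_{ij}\otimes A^c$ are globally generated, and then $m$ such that $m\varepsilon\geq c+1$.

Let $C\to\wh{Y}$ be a morphism from a smooth projective curve, and let $Q$ be a line bundle quotient of
the pull-back of $G$ to $C$. Choose $i$ with $\deg_CL_i$ minimal. For $j\neq i$ we have
$\deg_CL_j\geq\varepsilon\deg_CA$, hence $\deg_C(mL_j-cA)\geq\deg_CA$. The pull-back of one of the
quotients in the $i$th filtration has a nonzero map to $Q$. Therefore
\begin{equation}\label{eq_quotient}
\deg Q\geq\min\{m\deg_CL_i,\ \deg_CA\}.
\end{equation}
Every curve in $\PP(G)$ is dominated by such a pair $(C,Q)$, so $G$ is nef. If $W\subset\PP^n$ is a
proper subvariety, then all $L_i$ are ample on $\wh{\rho}^{\,-1}(W)$. By (\ref{eq_quotient}), there is
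$\varepsilon'>0$ such that $\cO_{\PP(G)}(1)-\varepsilon'\cO_{\PP^n}(1)$ is nef on $\PP(G\vert_W)$. Thus
$G\vert_W$ is ample.
\end{proof}

\section{Main results}

From now on $k=\Fbar$, with $p\geq 5$. We set $q=p^2$ and $h=(q+1)/2$; note that $h$ is odd. Let
$$B(y)=2(y-1)^2-1,\qquad f(y)=\frac{(y-1)^{q+1}}{B(y)^h}=\bigl(2-(y-1)^{-2}\bigr)^{-h}.$$
Since $2$ is a square in $\FF_q$, the roots $b_1,b_2$ of $B$ lie in $\FF_q$, and $2^h=2$ in $k$. We
have $b_1b_2=1/2$, and
\begin{equation}\label{eq_f}
f=1+O(y)\ \text{ at }y=0,\qquad f=b_1b_2+O(y^{-2})\ \text{ at }y=\infty.
\end{equation}
Using $2h=1$ in $k$, one also finds $f'=-f/((y-1)B)$.

We study the rational self-map of $\PP^1\times\PP^1$ given by
$$\Phi(x,y)=\bigl(y,\,f(y)/x^q\bigr).$$
As $\Phi^*k(x,y)=k(x^q,y)$, it is purely inseparable of degree $q$. In particular, it permutes the
divisorial valuations of $k(x,y)$, taken up to scaling.

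Let $\Lambda=\{1,b_1,b_2\}$, and let $c\mapsto\bar{c}$ be the involution of $\Lambda$ that exchanges
$b_1$ and $b_2$. Let $e_c$ be the order of $f$ at $c$, so that $e_1=q+1$ and $e_{b_1}=e_{b_2}=-h$. For
$c\in\Lambda$ we define two monomial valuations $v$:
\begin{enumerate}
\item[1)] $E_c$ has $v(x-c)=1$ and $v(y)=e_c$, and the residue of $y/(x-c)^{e_c}$ is transcendental
over $k$.
\item[2)] $E'_c$ has $v(y-c)=q$ and $v(x)=e_c$, and the residue of $x^q/(y-c)^{e_c}$ is transcendental
over $k$.
\end{enumerate}
They are centred at the six distinct points $(1,0)$, $(b_i,\infty)$, $(0,1)$, $(\infty,b_i)$. Let
$S\to\PP^1\times\PP^1$ be the weighted blow-up that extracts them. The surface $S$ is normal,
projective and $\QQ$-factorial, numerical and $\QQ$-linear equivalence agree on it, and
$$(E_c^2)=-\frac{1}{|e_c|},\qquad (E_c'^{\,2})=-\frac{1}{q|e_c|}.$$
For $c\in\PP^1$, let $G_c$ and $H_c$ be the strict transforms of the lines $x=c$ and $y=c$.

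\begin{lemma}\label{lem_morphism}
The map $\Phi$ is a finite bijective morphism $S\to S$. For $c\in\Lambda$ we have
$$\Phi^*E_c=H_c,\qquad\Phi^*E'_{\bar{c}}=E_c,\qquad\Phi^*G_c=qE'_c,$$
and furthermore
$$\Phi^*G_0=H_0,\qquad\Phi^*H_0=qG_\infty,\qquad\Phi^*G_\infty=H_\infty,\qquad\Phi^*H_\infty=qG_0.$$
\end{lemma}

\begin{proof}
We first check the formulas as statements about valuations. Write $x'=y$ and $y'=f(y)/x^q$. The last
four are immediate, because $f$ has neither a zero nor a pole at $0$ and $\infty$.

Along $H_c$, the functions $x'-c$ and $y'$ have orders $1$ and $e_c$, and the residue of
$y'/(x'-c)^{e_c}$ is a nonzero multiple of $x^{-q}$. This gives the first formula.

Along $E_c$, it follows from (\ref{eq_f}) that $f(y)-c\bar{c}$ has order at least $q+1$. Since
$x^q=c+(x-c)^q$, we get
$$y'-\bar{c}=-(\bar{c}/c)(x-c)^q+(\text{terms of order}>q).$$
Thus $y'-\bar{c}$ and $x'$ have orders $q$ and $e_c=e_{\bar{c}}$. The residue of
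$x'^{\,q}/(y'-\bar{c})^{e_c}$ is a nonzero multiple of that of $(y/(x-c)^{e_c})^q$. This gives the
second formula.

Along $E'_c$, the function $x'-c$ has order $q$, while $y'$ is a unit with transcendental residue. This
gives the third formula.

The map $\Phi$ restricts to a homeomorphism from $\GG_m\times(\GG_m\smallsetminus\Lambda)$ to
$(\GG_m\smallsetminus\Lambda)\times\GG_m$. The formulas match the prime divisors of $S$ outside the first
open set with those outside the second. Hence $\Phi$ permutes the prime divisors of $S$. Let $S'\to S$ be
the normalization of $S$ in the field extension given by $\Phi$; it is a finite homeomorphism. Then $\Phi$
factors through a birational map $S\dashrightarrow S'$ which is a bijection on prime divisors. Both
surfaces are normal and projective, so this map is an isomorphism by Zariski's Main Theorem.
\end{proof}

Let $F=G_\infty+h(E'_{b_1}+E'_{b_2})$ and $F'=H_\infty+h(E_{b_1}+E_{b_2})$ be the total transforms of the
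lines $x=\infty$ and $y=\infty$. Consider the $\QQ$-divisors
$$U=F-E_1-\tfrac{1}{2}(E_{b_1}+E_{b_2}),\qquad U'=F'-qE'_1-\tfrac{q}{2}(E'_{b_1}+E'_{b_2}),$$
and put $N=qU+U'$.

\begin{lemma}\label{lem_nef}
The $\QQ$-divisor $N$ is nef and not numerically trivial, $(N^2)=0$, and $\Phi^*N\sim_{\QQ}N$.
\end{lemma}

\begin{proof}
We have $(U^2)=-2/(q+1)$, $(U'^{\,2})=-2q/(q+1)$ and $(U\cdot U')=1$. If $N'=U+U'$, this gives
$$(N^2)=(N'^{\,2})=0,\qquad (N\cdot N')=\frac{(q-1)^2}{q+1}>0.$$
From $\Phi^*F\sim F'$ and $\Phi^*E_c=H_c\sim F'-qE'_c$ we obtain $\Phi^*U\sim_{\QQ}-U'$. From
$F'\sim H_0+(q+1)E_1$ we obtain
$$\Phi^*F'\sim qG_\infty+(q+1)H_1\sim qF+(q+1)U',$$
and so $\Phi^*U'\sim_{\QQ}qU+(q+1)U'$. It follows that $\Phi^*N\sim_{\QQ}N$ and $\Phi^*N'\sim_{\QQ}qN'$.

On numerical classes, $\Phi_*=q(\Phi^*)^{-1}$ multiplies the intersection form by $q$, multiplies $N$ by
$q$, and fixes $N'$. The orthogonal complement of $N$ and $N'$ is negative definite, so on it $\Phi_*$
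multiplies lengths by $\sqrt{q}$. Consequently, for an ample class $A$,
$$\lim_{j\to\infty}q^{-j}\Phi_*^jA=\frac{(A\cdot N')}{(N\cdot N')}\,N.$$
We have $(A\cdot N')>0$, because $(N'^{\,2})=0$ and $(N'\cdot F)=1$. Since $\Phi_*$ preserves nefness, $N$
is nef.
\end{proof}

\begin{theorem}\label{thm_surface}
No positive multiple of $N$ is numerically equivalent to an effective divisor.
\end{theorem}

The obstruction comes from the following statement about power series.

\begin{lemma}\label{key_lemma}
Let $\psi(z)=z+az^3+bz^5+O(z^6)\in k[[z]]$, with $a\neq 0$ and $2b\neq 3a^2$. Let
$\theta=z^mu(z)(dz/z)^{\otimes n}$, where $m\in\ZZ$, $n\geq 1$, and $u\in k[[z]]$ is a unit. If
$\psi^*\theta$ is a constant multiple of $\theta$, then $m/n=2/(p-1)$.
\end{lemma}

\begin{proof}
Comparing leading terms, we see that $\psi^*\theta=\theta$. Suppose first that $p\nmid n$. Extend $\psi$ to
$k((z^{1/n}))$ by $z^{1/n}\mapsto z^{1/n}(\psi/z)^{1/n}$, using the root with constant term $1$. Say that
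$\mu\in\frac{1}{n}\ZZ$ is \emph{admissible} if there is a $\psi$-invariant form
$$\eta=z^\mu w(z)\,\frac{dz}{z},\qquad w=1+w_1z+w_2z^2+\cdots\in k[[z]].$$
Taking an $n$th root of $\theta$ shows that $m/n$ is admissible.

The invariance of $\eta$ reads $(\psi/z)^{\mu-1}\,\psi'\cdot(w\circ\psi)=w$. The coefficient of $z^2$ gives
$(\mu+2)a=0$, so $\mu\equiv-2$ modulo $p$. Using this, we have
$$(\psi/z)^{\mu-1}\,\psi'=1+(2b-3a^2)z^4+O(z^5),\qquad w\circ\psi=w+aw_1z^3+2aw_2z^4+O(z^5).$$
Hence $2aw_2=3a^2-2b\neq 0$.

The Cartier operator acts termwise: it takes $cz^\lambda dz/z$ to $c^{1/p}z^{\lambda/p}dz/z$ if
$\lambda\equiv 0$ modulo $p$, and to zero otherwise. It commutes with $\psi^*$. Applying it to $\eta$, we
get an invariant form with leading term $w_2^{1/p}z^{(\mu+2)/p}dz/z$, all of whose exponents lie in
$(\mu+2)/p+\ZZ$. Thus $(\mu+2)/p$ is admissible, too. The map $\mu\mapsto(\mu+2)/p$ divides
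$\mu-\frac{2}{p-1}$ by $p$. As all iterates stay in $\frac{1}{n}\ZZ$, we conclude that $\mu=\frac{2}{p-1}$.

Suppose now that $p\mid n$, and write $\theta=g\,(dz)^{\otimes n}$. From $(g\circ\psi)(\psi')^n=g$ we see
that $dg/g$ is $\psi$-invariant. Since $2/(p-1)$ is not an integer, the case $n=1$ shows that $dg=0$. Hence
$\theta$ is the $p$th power of an invariant form, and we conclude by induction on $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_surface}]
Assume the contrary. Then there is an even $s>0$ such that $sN$ is Cartier, $\Phi^*(sN)\sim sN$, and
$H^0(S,sN)\neq 0$. Pull-back by $\Phi$ induces an injective $k$-linear endomorphism of this space. An
eigenvector gives an effective divisor $C\sim sN$ with $\Phi^*C=C$. Write $C=sN+\Div(P)$. Then $P(x,y)$ is
a polynomial, of degree at most $s$ in $y$. It is not divisible by $x$: we have $(\Phi^4)^*G_0=q^2G_0$, so
the coefficient of $G_0$ in $C$ is zero. In particular, the multiplicity $\nu$ of $P$ at the point $(0,1)$
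satisfies $\nu\leq s$.

\smallskip
\noindent\emph{Step 1: an invariant form.}
The divisor of $\Phi^*P/P$ is $s(N-\Phi^*N)$. No component of $N$ is the strict transform of a curve in the
affine $(x,y)$-plane. The coefficients of $H_\infty$, $E_1$ and $E_{b_i}$ in $N$ are $1$, $-q$ and
$\frac{1}{2}$. By Lemma~\ref{lem_morphism}, the part of $\Phi^*N$ that comes from the affine plane is
therefore $qG_0-qH_1+\frac{1}{2}(H_{b_1}+H_{b_2})$. With $T=(y-1)/x$ and $B=B(y)$, we obtain
\begin{equation}\label{eq_P}
\Phi^*P=c\,T^{qs}B^{-s/2}\,P
\end{equation}
for some $c\in k^*$. A direct computation gives
$$\Phi^*(xy)=T^{q+1}B^{-h}\,xy,\qquad\Phi^*dy=-T^qB^{-h-1}\,dy.$$
Put $n=s(q^2-1)$ and
$$\Theta=P^{3(q+1)}\,(xy)^{-sq(q+2)}\,(dy)^{\otimes n}.$$
The exponents of $T$ and $B$ in $\Phi^*\Theta/\Theta$ are
$$sq(q+1)\bigl(3-(q+2)+(q-1)\bigr)\quad\text{and}\quad-sh\bigl(3-q(q+2)+(q+3)(q-1)\bigr).$$
Both vanish, so $\Phi^*\Theta$ is a constant multiple of $\Theta$.

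\smallskip
\noindent\emph{Step 2: an invariant formal curve.}
For $e\in k[[t]]$ of order exactly one, let $\gamma_e(t)=(t,1+e(t))$. Then
$\Phi(\gamma_e)=(1+e,\phi_e)$, where
\begin{equation}\label{eq_phi}
\phi_e(t)=f(1+e)/t^q=-t\,(e/t)^{q+1}(1-2e^2)^{-h}
\end{equation}
has order one. Applying $\Phi$ once more, we get $\Phi^2\circ\gamma_e=\gamma_{Re}\circ\phi_e$, where the
series $Re$ is defined by
$$1+Re=\frac{f(t)}{(1+e\circ\phi_e^{-1})^q}.$$
Note that $Re\equiv f-1$ modulo $t^q$. As $f'(0)=1$, the series $Re$ has order one. If $e\equiv e'$ modulo
$t^j$, with $j\geq 2$, then $\phi_e\equiv\phi_{e'}$ modulo $t^j$, and so $Re\equiv Re'$ modulo $t^{qj}$. It
follows that for every $e_0$ the sequence $R^je_0$ converges to a fixed point of $R$.

The functions $T$ and $B$ pull back to units of $k[[t]]$ under both $\gamma_e$ and $\Phi(\gamma_e)$. By
(\ref{eq_P}), we have $\ord_tP(\gamma_{Re})=\ord_tP(\gamma_e)$. Start with $e_0=\lambda t$ for a general
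$\lambda\in k^*$, so that $\ord_tP(\gamma_{e_0})=\nu$. Let $e=\lim R^je_0$, $\gamma=\gamma_e$ and
$\phi=\phi_e$. Then $\Phi^2\circ\gamma=\gamma\circ\phi$ and $\ord_tP(\gamma)=\nu$.

Hence $\theta=\gamma^*\Theta$ is nonzero, and $\phi^*\theta$ is a constant multiple of $\theta$. It has the
form $t^mu(t)(dt/t)^{\otimes n}$, where $u$ is a unit and
$$m=3(q+1)\nu-sq(q+2)+s(q^2-1)\leq s(q+2).$$
Therefore
\begin{equation}\label{eq_bound}
\frac{m}{n}\leq\frac{q+2}{q^2-1}<\frac{2}{p-1}.
\end{equation}

\smallskip
\noindent\emph{Step 3: the expansion of $\phi$.}
For a series $g$ with constant term $1$, we have $g^h\equiv g^{1/2}$ modulo $t^q$. From $e\equiv f-1$ and
(\ref{eq_phi}) we get, modulo $t^q$ and hence modulo $t^6$,
$$(1+e)^{-2}\equiv 2-(1-t)^{-2},\qquad\phi\equiv\beta(-e),$$
where $\beta(t)=t(1-2t^2)^{-1/2}=t+t^3+\frac{3}{2}t^5+\cdots$. We pass to the coordinate
$z=\frac{1}{2}\bigl((1-t)^{-2}-1\bigr)$. By the first congruence, $t\mapsto-e(t)$ becomes $z\mapsto-z$, modulo
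$z^6$. Since $dz/dt=(1-t)^{-3}$ and
$$\frac{t}{1-t}=\sqrt{1+2z}-1=z-\tfrac{1}{2}z^2+\tfrac{1}{2}z^3+\cdots,$$
the map $\beta$ becomes
$$z\mapsto z+\Bigl(\frac{t}{1-t}\Bigr)^3+\tfrac{3}{2}t^5+O(t^6)
=z+z^3-\tfrac{3}{2}z^4+\tfrac{15}{4}z^5+O(z^6).$$
In the coordinate $z$ we thus have
$$\phi(z)=-z-z^3-\tfrac{3}{2}z^4-\tfrac{15}{4}z^5+O(z^6),\qquad
\phi(\phi(z))=z+2z^3+\tfrac{21}{2}z^5+O(z^6).$$
For $a=2$ and $b=21/2$ we have $2b-3a^2=9\neq 0$. Lemma~\ref{key_lemma}, applied to $\psi=\phi\circ\phi$,
gives $m/n=2/(p-1)$. This contradicts (\ref{eq_bound}).
\end{proof}

\begin{corollary}\label{cor_surface}
There is a normal projective rational surface over $k$ that carries a critical line bundle.
\end{corollary}

\begin{proof}
Let $\mathcal{N}$ be the set of curves $\Gamma\subset S$ with $(N\cdot\Gamma)=0$. If $D\neq 0$ is an effective
$\QQ$-divisor with components in $\mathcal{N}$, then $(D^2)<0$. Indeed, otherwise the Hodge index theorem would
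make $D$ numerically a positive multiple of $N$, contrary to Theorem~\ref{thm_surface}. Separating positive and
negative parts, we get $(D^2)<0$ for every nonzero $\QQ$-divisor with components in $\mathcal{N}$. So
$\mathcal{N}$ is finite, with negative definite intersection matrix.

Let $A$ be ample on $S$. There is an effective $\QQ$-divisor $D$ with components in $\mathcal{N}$ such that $A+D$
has degree zero on each of these curves. Both $A+D$ and $A+D+N$ are nef and big, and the curves on which they
have degree zero are exactly those in $\mathcal{N}$. A nef and big line bundle on a projective surface over
$\Fbar$ is semiample \cite{Artin,Keel}. Hence both divisors define the same birational contraction $S\to X$ onto
a normal projective surface, and a positive multiple of their difference $N$ is the pull-back of a line bundle
$L$ on $X$. It has positive degree on all curves, and $(L^2)=0$.
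\end{proof}

We are ready to prove the two theorems stated at the beginning.

\begin{proof}[Proof of Theorem~\ref{thm_main}]
By Corollary~\ref{cor_surface} and Theorem~\ref{thm_product}, there is a critical line bundle $L$ on a normal
projective $n$-fold $Y$. This proves i).

For ii), embed $Y$ as a proper subvariety of a projective space $V$, and apply Lemma~\ref{lem_extension} with
$V_0=Y$ and $G=L$. The variety $\PP(E)$ is smooth and rational, it contains $\PP(L)\simeq Y$ as a proper subvariety,
and $M=\cO_{\PP(E)}(1)$ is nef and restricts to $L$. Every null subvariety of $M$ lies in $Y$. Since $L$ is
critical, $Y$ is the only one. In particular $M$ is big, and $\BB(M)=Y$ by \cite[Theorem 1.1]{CMM}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_bundles}]
Each $V_i$ carries a nef vector bundle $G_i$ which is ample on every proper subvariety and is not ample. If $V_i$
is a curve, take $G_i=\cO_{V_i}$. If $n=\dim(V_i)\geq 2$, then Corollary~\ref{cor_surface},
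Theorem~\ref{thm_product} and Lemma~\ref{lem_pushforward} give such a bundle on $\PP^n$, and we pull it back by a
finite surjective morphism $V_i\to\PP^n$.

Let $E_i\to G_i$ be the surjection given by Lemma~\ref{lem_extension}. If $W\supseteq V_i$, then $E_i\vert_W$ is not
ample, since $G_i$ is a quotient of $E_i\vert_{V_i}$. If $W\not\supseteq V_i$, then a null subvariety of
$\PP(E_i\vert_W)$ would lie in $\PP(G_i\vert_{W\cap V_i})$, on which $\cO(1)$ is ample. So there is none, and
$E_i\vert_W$ is ample by the Nakai--Moishezon criterion. We may therefore take $E=E_1\oplus\cdots\oplus E_r$.
\end{proof}

\begin{remark}
Since $(\Phi^4)^*$ multiplies each of $G_0$, $H_0$, $G_\infty$, $H_\infty$ by $q^2$, fixes the class of $N$, and
multiplies intersection numbers by $q^4$, these four curves belong to $\mathcal{N}$. They form a cycle, which is
contracted to a singular point of $X$. This is why the construction does not give a smooth surface.
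\end{remark}

\begin{thebibliography}{99}

\bibitem{Artin}
M.~Artin, Some numerical criteria for contractability of curves on algebraic surfaces,
Amer. J. Math. \textbf{84} (1962), 485--496.

\bibitem{Birkar}
C.~Birkar, The augmented base locus of real divisors over arbitrary fields,
Math. Ann. \textbf{368} (2017), 905--921.

\bibitem{BS}
I.~Biswas and S.~Subramanian, On a question of Sean Keel, arXiv:1102.0606.

\bibitem{CMM}
P.~Cascini, J.~M\textsuperscript{c}Kernan and M.~Musta\c{t}\u{a}, The augmented base locus in positive
characteristic, Proc. Edinb. Math. Soc. (2) \textbf{57} (2014), 79--87.

\bibitem{Drinfeld}
V.~G.~Drinfeld, Moduli varieties of $F$-sheaves, Funct. Anal. Appl. \textbf{21} (1987), 107--122.

\bibitem{GRP}
B.~Grammaticos, A.~Ramani and V.~Papageorgiou, Do integrable mappings have the Painlev\'e property?,
Phys. Rev. Lett. \textbf{67} (1991), 1825--1828.

\bibitem{Hartshorne}
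R.~Hartshorne, \emph{Ample subvarieties of algebraic varieties}, Lecture Notes in Math. 156,
Springer-Verlag, Berlin, 1970.

\bibitem{Hirota}
R.~Hirota, Nonlinear partial difference equations III: discrete sine-Gordon equation,
J. Phys. Soc. Japan \textbf{43} (1977), 2079--2086.

\bibitem{Jouanolou}
J.-P.~Jouanolou, \emph{Th\'eor\`emes de Bertini et applications}, Progress in Math. 42,
Birkh\"auser, Boston, 1983.

\bibitem{Keel}
S.~Keel, Basepoint freeness for nef and big line bundles in positive characteristic,
Ann. of Math. (2) \textbf{149} (1999), 253--286.

\bibitem{Keel2}
S.~Keel, Polarized pushouts over finite fields, Comm. Algebra \textbf{31} (2003), 3955--3982.

\bibitem{Langer}
A.~Langer, On positivity and semistability of vector bundles in finite and mixed characteristics,
arXiv:1301.4450.

\bibitem{LRL}
K.-O.~Lindahl and J.~Rivera-Letelier, Generic parabolic points are isolated in positive characteristic,
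Nonlinearity \textbf{29} (2016), 1596--1621.

\bibitem{MS}
V.~B.~Mehta and S.~Subramanian, Nef line bundles which are not ample,
Math. Z. \textbf{219} (1995), 235--244.

\bibitem{Nakamaye}
M.~Nakamaye, Stable base loci of linear series, Math. Ann. \textbf{318} (2000), 837--847.

\bibitem{Subramanian}
S.~Subramanian, Mumford's example and a general construction,
Proc. Indian Acad. Sci. Math. Sci. \textbf{99} (1989), 197--208.

\bibitem{Totaro}
B.~Totaro, Moving codimension-one subvarieties over finite fields,
Amer. J. Math. \textbf{131} (2009), 1815--1833.

\end{thebibliography}

\end{document}
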